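\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, booktabs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Pb}{P_{\bullet}}
\newcommand{\Pw}{P_{\circ}}

\title{On Avoidable Faces of Polytopes and Their Duals:\\
A Counterexample to the Simplex--Cosimplex Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kalai's simplex--cosimplex conjecture predicts that, for every $k$, a convex polytope of sufficiently high dimension or its dual has a $k$-dimensional simplex as a face. The statement was known to fail for cell decompositions of spheres. We show that it fails for convex polytopes, for every $k\ge3$. In each dimension $d\ge3$ we give an explicit centrally symmetric cubical polytope with integer vertices such that every facet of its dual is combinatorially a product of triangles and segments. Thus the polytope has no triangle and its dual has no tetrahedron.

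The same construction gives self-dual polytopes without tetrahedra in all even dimensions, and cubical polytopes for which almost all facets of the dual are cubes. It is based on a discrete form of elliptic coordinates on the sphere. Convexity follows from the positivity of the residues of a rational function with interlacing zeros and poles.
\end{abstract}

\section{Introduction}

By Euler's formula, a $3$-polytope has a triangular face or a vertex of degree three \cite{Grunbaum}. In other words, a triangle appears in the polytope $P$ or in its dual $P^*$. Both alternatives are needed. The cube has no triangles in any dimension, but its dual, the cross-polytope, has only simplices as proper faces. It is natural to ask whether a polytope without large simplex faces must always have them in its dual.

Questions of this kind go back to Kalai's study \cite{Kalai} of the faces that high-dimensional polytopes are forced to have. We use the following thresholds.

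\begin{definition}
For integers $\ell,k\ge2$, let $f^*(\ell,k)$ be the least $d$ with the following property: whenever $\dim P\ge d$, either $P$ has a simplex $\ell$-face or $P^*$ has a simplex $k$-face. We put $f^*(\ell,k)=\infty$ if no $d$ has this property.
\end{definition}

The function $f^*$ is symmetric, and it is nondecreasing in each variable.

\begin{conjecture}[Kalai's simplex--cosimplex conjecture; see \cite{Adiprasito,Kal17}]\label{conj:main}
For every $k\ge2$ we have $f^*(k,k)<\infty$.
\end{conjecture}

The conjecture is trivial for simple and for simplicial polytopes. It holds for zonotopes, because every zonotope has a simple vertex by a theorem of Shannon \cite{Shannon}. It would imply Perles' conjecture that every polytope of high dimension has a $k$-simplex as a \emph{quotient}, that is, as an interval of its face lattice. Meisinger, Kleinschmidt and Kalai \cite{MKK} proved this weaker statement for $k=3$. In the negative direction, the closest earlier work is that of Adiprasito \cite{Adiprasito}, who showed that the analogue of Conjecture~\ref{conj:main} fails for cell decompositions of spheres that are not required to be convex. For convex polytopes, to our knowledge, the finiteness of $f^*(\ell,k)$ had not been decided for any pair $\ell,k\ge2$. Table~\ref{tab:known} collects these facts.

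\begin{table}[htbp]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
\textbf{Class} & \textbf{Conclusion} & \textbf{Reference}\\
\midrule
$3$-polytopes & $P$ or $P^*$ has a triangle & \cite{Grunbaum}\\
Zonotopes & $P^*$ has a simplex facet & \cite{Shannon}\\
$d$-polytopes, $d\ge9$ & some quotient is a tetrahedron & \cite{MKK}\\
Nonconvex spheres & the conjecture fails & \cite{Adiprasito}\\
Convex polytopes & the conjecture fails for all $k\ge3$ & Theorem~\ref{thm:A}\\
\bottomrule
\end{tabular}
\caption{Simplex faces of a polytope and its dual.}
\label{tab:known}
\end{table}

A related topic is the way De Loera, Fang, Guo, Lu and Zheng \cite{DFGLZ} control simplex faces in their work on the cube--simplex conjecture. They show that in a simple polytope the triangles at a vertex group the edges at that vertex into disjoint cliques, each spanning a simplex face \cite[proof of Proposition~2.6]{DFGLZ}. So avoiding tetrahedra is a local matter: the triangles at each vertex must form a matching. To raise the dimension while keeping the cliques small, they take products \cite[Lemma~3.2]{DFGLZ}.

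A product is of no direct use against Conjecture~\ref{conj:main}, since the dual of a product of $r$ polytopes of positive dimension has a simplex $(r-1)$-face. But the condition to be met is local, so it is enough that each \emph{facet} of $P$ and of $P^*$ be a product of small factors. We construct such polytopes.

\paragraph{Our Contributions:} We prove three theorems, all from one construction.
\begin{itemize}
\item First, in Section~\ref{sec:A} we disprove Conjecture~\ref{conj:main}.

\begin{maintheorem}\label{thm:A}
For $d\ge3$, let $P_d\subset\R^d$ be the convex hull of the points
\[
\bigl(\pm p(0),\ \pm p(3),\ \pm p(6),\ \dots,\ \pm p(3d-3)\bigr),
\]
where the signs are independent and $p(z)=\prod_{i=1}^{d-1}(z-\mu_i)$ with $\mu_i\in\{3i-2,\,3i-1\}$. Then $P_d$ is a cubical $d$-polytope, and every facet of $P_d^*$ is combinatorially a product of triangles and segments.

In particular, $P_d$ has no triangular face and $P_d^*$ has no tetrahedral face. Hence $f^*(\ell,k)=\infty$ for all $\ell,k\ge2$ with $(\ell,k)\neq(2,2)$.
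\end{maintheorem}

\item Second, Conjecture~\ref{conj:main} would force large simplex faces in self-dual polytopes. In Section~\ref{sec:B} we show that this special case is false too.

\begin{maintheorem}\label{thm:B}
For every even $d\ge4$ there is a centrally symmetric $d$-polytope that is linearly isomorphic to its polar and has no tetrahedral face. For every odd $d\ge5$ there is a self-dual $d$-polytope with no simplex $4$-face.
\end{maintheorem}

\item Third, in Section~\ref{sec:C} we show that our cubical examples are extremal in two respects.

\begin{maintheorem}\label{thm:C}
Let $d\ge4$.
\begin{enumerate}
\item For every $\delta>0$ there is a cubical $d$-polytope $P$ such that $P^*$ has no tetrahedral face and all but a fraction at most $\delta$ of the facets of $P^*$ are cubes.
\item If $P$ is a cubical $d$-polytope and $P^*$ has no tetrahedral face, then every vertex of $P$ has degree at least $\lceil 3(d-1)/2\rceil$. The polytope $P_d$ attains this bound.
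\end{enumerate}
\end{maintheorem}
\end{itemize}

We do not decide whether $f^*(2,2)$ is finite; see Remark~\ref{rm:22}. Our examples have large cube faces, so they conflict neither with the cube--simplex conjecture nor with Perles' conjecture.

The formula for our vertices is an instance of the discrete confocal coordinates of Bobenko, Schief, Suris and Techter \cite{BSST1,BSST2}. Remark~\ref{rm:confocal} says what is taken from there and what is added.

\medskip
\noindent{\bf Notation:} As in \cite{DFGLZ}, $\sigma^d$ is the $d$-simplex, $C^d$ is the $d$-cube, and $s(P)$ is the maximum dimension of a simplex face of $P$. The symbol $\cong$ means combinatorial equivalence, and a polytope is \emph{cubical} if all its facets are combinatorial cubes. If the origin is interior to $P$, we take $P^*$ to be the polar $\{y:\langle x,y\rangle\le1\text{ for all }x\in P\}$. Since the faces of a product are the products of faces,
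\begin{equation}\label{eq:product}
s(P_1\times P_2)=\max\{s(P_1),s(P_2)\}.
\end{equation}
Throughout, $n=d-1$, and the coordinates of $\R^d$ are $x_0,\dots,x_n$. Sign vectors $\varepsilon\in\{\pm1\}^d$ act on $\R^d$ coordinatewise.

\section{A polar pair of local products: Proof of Theorem A}\label{sec:A}

We define two finite sets of vectors, black and white, by the same formula. We show that the inner product of a black and a white vector is at most $1$, and we determine when it equals $1$. This produces a list of facets of the convex hull of the black vectors, each of them a product. Finally we show that the list is complete. Since the two colors play the same role, this describes the facets of the dual as well.

\subsection{Two lemmas on real roots}

The first lemma is the source of the product structure. Let $I_1,\dots,I_r$ be closed bounded intervals of positive length with pairwise disjoint interiors. In the $r$-dimensional affine space of monic real polynomials of degree $r$, put
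\[
Q(I_1,\dots,I_r):=\Big\{\prod_{i=1}^r(z-\mu_i):\ \mu_i\in I_i\Big\}.
\]
For $r=0$ this is a single point.

\begin{lemma}\label{lm:roots}
Let $Q=Q(I_1,\dots,I_r)$, and let $\Lambda$ be the set of endpoints of the intervals. Suppose that the connected components of $I_1\cup\dots\cup I_r$ consist of $r_1,\dots,r_c$ intervals.
\begin{enumerate}
\item $Q$ is a convex $r$-polytope, and $Q\cong\sigma^{r_1}\times\dots\times\sigma^{r_c}$.
\item The facets of $Q$ are the sets $\{p\in Q:p(\lambda)=0\}$ for $\lambda\in\Lambda$. At a vertex of $Q$, each $\mu_i$ is an endpoint of $I_i$.
\item If $a\in\R$ is not interior to any $I_i$, then $p\mapsto|p(a)|$ is an affine function on $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a$ as in (3), let $N(a)$ be the number of intervals contained in $[a,\infty)$. The other intervals lie in $(-\infty,a]$, so $(-1)^{N(a)}p(a)\ge0$ for all $p\in Q$. This proves (3), and it shows that $Q$ lies in the polyhedron
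\[
Q':=\{p\text{ monic of degree }r:\ (-1)^{N(\lambda)}p(\lambda)\ge0\text{ for all }\lambda\in\Lambda\}.
\]
The values of $N$ at the two endpoints of $I_i$ differ by one. Hence a polynomial that satisfies all these inequalities strictly has a root in the interior of each $I_i$, and so belongs to $Q$. Such polynomials exist (take the midpoints as roots), so they are dense in $Q'$. As $Q$ is compact, $Q=Q'$, and this is an $r$-polytope.

The nonempty faces of $Q$ correspond to the sets $Z(p)=\{\lambda\in\Lambda:p(\lambda)=0\}$ with $p\in Q$, ordered by reverse inclusion. A component made of $r_h$ intervals contains $r_h+1$ points of $\Lambda$ and only $r_h$ roots of $p$. So $Z(p)$ omits a point of each component.

Conversely, let $Z\subseteq\Lambda$ omit a point of each component, and fix one omitted point in each. Within a component, assign to each interval on the left of that point its left endpoint, and to each interval on the right its right endpoint. Let $\mu_i$ be the endpoint assigned to $I_i$ if this endpoint is in $Z$, and the midpoint of $I_i$ otherwise. The resulting polynomial has $Z(p)=Z$.

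Thus the sets $Z(p)$ are the unions of proper subsets of $c$ disjoint sets of sizes $r_1+1,\dots,r_c+1$. This is the face poset of $\sigma^{r_1}\times\dots\times\sigma^{r_c}$. The facets correspond to singletons. The vertices correspond to sets of size $r$, so all their roots lie in $\Lambda$.
\end{proof}

The second lemma is classical. It is the source of convexity.

\begin{lemma}\label{lm:residue}
Let $\nu_0\le\mu_1\le\nu_1\le\dots\le\mu_r\le\nu_r$, where the $\nu_l$ are distinct, and let
\[
F(z)=\frac{(z-\mu_1)\cdots(z-\mu_r)}{(z-\nu_0)\cdots(z-\nu_r)}.
\]
The residues of $F$ at $\nu_0,\dots,\nu_r$ are nonnegative and add up to $1$. The residue at $\nu_m$ is zero only if $\nu_m$ is one of the $\mu_l$.
\end{lemma}

\begin{proof}
The residue at $\nu_m$ equals
\[
\prod_{l\le m}\frac{\nu_m-\mu_l}{\nu_m-\nu_{l-1}}\ \cdot\ \prod_{l>m}\frac{\mu_l-\nu_m}{\nu_l-\nu_m},
\]
and each factor is nonnegative. The sum of the residues is $\lim_{z\to\infty}zF(z)=1$.
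\end{proof}

\subsection{The construction}

Fix integers $a_0<a_1<\dots<a_n$ with
\begin{equation}\label{eq:gap}
a_i-a_{i-1}\ge2\qquad(1\le i\le n),
\end{equation}
and put $q(z):=\prod_{j=0}^n(z-a_j)$.

\begin{definition}
The \emph{cells} are the points $\{a_0\},\dots,\{a_n\}$ and the unit intervals $[t,t+1]\subseteq[a_0,a_n]$ with $t$ an integer. List them from left to right, placing $\{a_j\}$ between $[a_j-1,a_j]$ and $[a_j,a_j+1]$. Color them alternately white and black, with $\{a_0\}$ white. Two cells are \emph{neighbors} if they are consecutive in the list. Neighbors meet in a single integer, their \emph{label}. For $1\le i\le n$, the \emph{block} $B_i$ is the set of cells contained in $[a_{i-1},a_i]$.
\end{definition}

For example, if $(a_0,a_1,a_2)=(0,3,6)$, the list is as follows, with the black cells underlined:
\[
\{0\},\ \underline{[0,1]},\ [1,2],\ \underline{[2,3]},\ \{3\},\ \underline{[3,4]},\ [4,5],\ \underline{[5,6]},\ \{6\}.
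\]
The cell $\{3\}$ belongs to both blocks. The intervals $[2,3]$ and $[3,4]$ intersect, but they are not neighbors. In general, by \eqref{eq:gap}, every block contains intervals of both colors.

\begin{definition}
A \emph{state} is a sequence $K=(K_1,\dots,K_n)$ of cells $K_i\in B_i$ that all have the same color. It is \emph{proper} if no point $\{a_j\}$ occurs in it twice. We put
\[
E(K):=\{j:\ \{a_j\}\text{ is an entry of }K\},
\]
and we let $t(K)$ be the number of indices $i$ with $K_i=[a_i-1,a_i]$ and $K_{i+1}=[a_i,a_i+1]$. For two states we write $J\sim K$ if $J_i$ and $K_i$ are neighbors for every $i$.
\end{definition}

Next we attach a rational function $\varphi_i(I)$ of $z$ to each cell $I\in B_i$. Put $\varphi_i([a_{i-1},a_{i-1}+1])=1$, and determine the others by the rule
\begin{equation}\label{eq:rule}
\varphi_i(I)\,\varphi_i(I')=z-\lambda\qquad\text{if $I,I'\in B_i$ are neighbors with label }\lambda.
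\end{equation}
If $I$ is an interval, then $\varphi_i(I)$ is a product of factors $(z-\lambda)^{\pm1}$ with $a_{i-1}<\lambda<a_i$. If $I=\{a_j\}$, then $\varphi_i(I)$ is $z-a_j$ times such a product. Therefore, for a state $K$, the function
\[
R_K:=\prod_{i=1}^n\varphi_i(K_i)
\]
has no pole at $a_j$, and its order of vanishing at $a_j$ is the number of entries of $K$ equal to $\{a_j\}$.

\begin{definition}\label{def:polytopes}
For a state $K$ of either color, define $v(K)\in\R^d$ by
\begin{equation}\label{eq:vector}
v_j(K):=\frac{|R_K(a_j)|}{\sqrt{|q'(a_j)|}}\qquad(0\le j\le n).
\end{equation}
With $\varepsilon$ ranging over $\{\pm1\}^d$, put
\[
\Pb:=\conv\{\varepsilon v(J):J\text{ black}\},\qquad
\Pw:=\conv\{\varepsilon v(K):K\text{ white}\}.
\]
\end{definition}

Note that $v_j(K)=0$ if and only if $j\in E(K)$. There are states of both colors that consist of intervals only. So $\Pb$ and $\Pw$ are $d$-polytopes with the origin in their interiors.

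\begin{lemma}\label{lm:pairing}
If $J$ is a black state and $K$ is a white state, then $\langle v(J),v(K)\rangle\le1$. Equality holds if and only if $J\sim K$.
\end{lemma}

\begin{proof}
The cells $J_i$ and $K_i$ have different colors, so they are an odd number $2m_i+1$ of steps apart in the list. Let $\lambda_0<\lambda_1<\dots<\lambda_{2m_i}$ be the labels of these steps. They lie in $[a_{i-1},a_i]$. Taking the alternating product of the relations \eqref{eq:rule} gives
\begin{equation}\label{eq:telescope}
\varphi_i(J_i)\,\varphi_i(K_i)=\frac{(z-\lambda_0)(z-\lambda_2)\cdots(z-\lambda_{2m_i})}{(z-\lambda_1)(z-\lambda_3)\cdots(z-\lambda_{2m_i-1})}.
\end{equation}
Hence $F:=R_JR_K/q$ has the form required in Lemma~\ref{lm:residue}. The $\nu_l$ are the numbers $a_0,\dots,a_n$ together with the poles of the functions \eqref{eq:telescope}.

The residue of $F$ at $a_j$ is $R_J(a_j)R_K(a_j)/q'(a_j)$. Being nonnegative, it equals $v_j(J)v_j(K)$. So $1-\langle v(J),v(K)\rangle$ is the sum of the residues at the other $m_1+\dots+m_n$ poles. Each of these poles lies in an open interval $(a_{i-1},a_i)$ and differs from all the zeros, so its residue is positive. The sum is therefore nonnegative, and it is zero exactly when all $m_i$ are zero.
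\end{proof}

\begin{remark}\label{rm:confocal}
If $p$ is monic of degree $n$ with a root $\mu_i$ in each $[a_{i-1},a_i]$, then the equations $x_j^2=p(a_j)/q'(a_j)$ define points of the unit sphere. The $\mu_i$ are their classical elliptic coordinates, and $x_j$ is a constant times $\prod_i\sqrt{|a_j-\mu_i|}$. Rule \eqref{eq:rule} makes $\varphi_i$ a discrete square root. This way of discretizing confocal coordinates is due to Bobenko, Schief, Suris and Techter \cite{BSST1,BSST2}, as is the resulting polarity between neighboring points of two interleaved grids, which is the ``if'' part of Lemma~\ref{lm:pairing}. What we add is global: the inequality for all pairs of states, and the determination of all facets of the convex hulls, including those at the places $\mu_i=\mu_{i+1}$ where the coordinates degenerate.
\end{remark}

\subsection{The facets}

Let $K$ be a white state. The vectors $v(J)$ and $v(K)$ are nonnegative, so Lemma~\ref{lm:pairing} gives $\langle\varepsilon v(J),v(K)\rangle\le1$ for every black $J$ and every $\varepsilon$. By the sign symmetry,
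\begin{equation}\label{eq:inclusion}
\Pw\subseteq\Pb^*.
\end{equation}
Moreover,
\[
\Phi(K):=\{x\in\Pb:\ \langle x,v(K)\rangle=1\}
\]
is a face of $\Pb$. We call the points $\varepsilon v(J)$ with $J$ black the \emph{generators}. Every face of $\Pb$ is the convex hull of the generators that it contains, and by Lemma~\ref{lm:pairing},
\begin{equation}\label{eq:generators}
\varepsilon v(J)\in\Phi(K)\iff J\sim K\ \text{ and }\ \varepsilon_jv_j(J)\ge0\text{ for all }j\notin E(K).
\end{equation}

\begin{proposition}\label{prop:facet}
If $K$ is a proper white state, then $\Phi(K)$ is a facet of $\Pb$, and
\[
\Phi(K)\cong(\sigma^2)^{t(K)}\times C^{\,n-2t(K)}.
\]
\end{proposition}

\begin{proof}
Write $E=E(K)$. Since $K$ is proper, $|E|$ of its entries are points, and the other $r=n-|E|$ are intervals. Let $Q$ be the polytope of Lemma~\ref{lm:roots} for these $r$ intervals. Two of them meet only if they form a pair counted by $t(K)$. By \eqref{eq:gap}, no unit interval contains both $a_{i-1}$ and $a_i$, so these pairs form a matching. Hence
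\[
Q\cong(\sigma^2)^{t(K)}\times C^{\,r-2t(K)}.
\]

Let $J\sim K$, and let $\lambda_i$ be the label of $J_i$ and $K_i$. If $K_i=\{a_j\}$, then $J_i$ is its only neighbor in $B_i$, and $\lambda_i=a_j$. If $K_i$ is an interval, then the two choices of $J_i$ correspond to the two endpoints $\lambda_i$ of $K_i$. Put
\[
p_J(z):=\prod_{i:\ K_i\text{ is an interval}}(z-\lambda_i).
\]
The polynomials $p_J$ lie in $Q$, and they include all vertices of $Q$ by Lemma~\ref{lm:roots}(2).

As $K$ is proper, the function $\rho:=R_K/\prod_{j\in E}(z-a_j)$ is finite and nonzero at every $a_j$. By \eqref{eq:rule} we have $R_JR_K=\prod_{i=1}^n(z-\lambda_i)$, that is, $R_J=p_J/\rho$. Therefore
\begin{equation}\label{eq:u}
v_j(J)=u_j(p_J),\qquad\text{where}\quad u_j(p):=\frac{|p(a_j)|}{|\rho(a_j)|\sqrt{|q'(a_j)|}}.
\end{equation}
By Lemma~\ref{lm:roots}(3), each $u_j$ is affine on $Q$; there it is a fixed nonzero multiple of $p(a_j)$. If $j\in E$, then $\{a_j\}$ is white, so the unit intervals containing $a_j$ are black and are not entries of $K$. Thus $u_j>0$ on $Q$ for $j\in E$.

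Now consider the polytope
\[
D:=\{(p,y)\in Q\times\R^E:\ -u_j(p)\le y_j\le u_j(p)\text{ for all }j\in E\},
\]
a deformed product in the spirit of Amenta and Ziegler \cite{AZ}. The map $(p,s)\mapsto(p,(s_ju_j(p))_{j\in E})$ is a bijection from $Q\times[-1,1]^E$ onto $D$, and it preserves the set of defining inequalities that are tight at a point. So $D\cong Q\times C^{|E|}$, and $D$ is the convex hull of the points $(p_J,(\pm u_j(p_J))_{j\in E})$ with $J\sim K$.

Define an affine map $\iota\colon D\to\R^d$ by
\[
\iota(p,y)_j:=\begin{cases}y_j,&j\in E,\\ u_j(p),&j\notin E.\end{cases}
\]
It is injective, because $p$ has degree $r$ and is determined by its values at the $r+1$ points $a_j$ with $j\notin E$. By \eqref{eq:generators} and \eqref{eq:u}, it maps the points $(p_J,(\pm u_j(p_J))_{j\in E})$ onto the set of generators in $\Phi(K)$. Hence $\Phi(K)=\iota(D)$. This is a polytope of dimension $r+|E|=n$ and of the stated type.
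\end{proof}

We now show that, up to signs, there are no other facets.

\begin{theorem}\label{thm:polar}
The polytopes $\Pb$ and $\Pw$ are polar to each other. The facets of $\Pb$ are given by the equations $\langle x,\varepsilon v(K)\rangle=1$ with $K$ a proper white state, and those of $\Pw$ by the same equations with $K$ a proper black state. In both cases the facet is combinatorially $(\sigma^2)^{t(K)}\times C^{\,n-2t(K)}$.
\end{theorem}

\begin{proof}
Let $\mathcal F$ be the set of facets $\varepsilon\Phi(K)$ of $\Pb$, where $K$ is proper and white. We claim that every ridge of $\Pb$ that lies in one member of $\mathcal F$ lies in a second one.

We will use the following move. If the entry $K_i$ of a white state $K$ is a point, then to \emph{release} it is to replace it by the cell of $B_i$ two steps away. The new entry is a white interval, by \eqref{eq:gap}. The only neighbor of $K_i$ in $B_i$ is also a neighbor of the new entry. Hence
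\begin{equation}\label{eq:release}
J\sim K\ \Longrightarrow\ J\sim K'\qquad\text{if $K'$ arises from $K$ by releasing an entry.}
\end{equation}

By the sign symmetry it suffices to consider a facet $G$ of $\Phi(K)$, with $K$ proper. We keep the notation of the previous proof. Then $G$ is the image under $\iota$ of a facet of $D$. That facet is given either by $y_j=\pm u_j(p)$ with $j\in E$, or by $p(\lambda)=0$ with $\lambda$ an endpoint of an interval entry of $K$. There are three cases.

\smallskip
\noindent\emph{Case 1: $G$ is given by $y_j=\pm u_j(p)$ with $j\in E$.}
The facet $\Phi(K)$ is invariant under changing the sign of $x_j$, so we may assume that the sign is $+$. Let $K'$ arise from $K$ by releasing the entry $\{a_j\}$. Then $K'$ is proper and $E(K')=E\setminus\{j\}$. The generators in $G$ have $x_j>0$, so they lie in $\Phi(K')$ by \eqref{eq:generators} and \eqref{eq:release}. Also $\Phi(K')\ne\Phi(K)$, because $x_j\ge0$ on $\Phi(K')$, while $x_j$ takes negative values on $\Phi(K)$.

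\smallskip
\noindent\emph{Case 2: $G$ is given by $p(\lambda)=0$, and $\lambda=a_j$ for some $j$.}
Here $u_j$ vanishes somewhere on $Q$, so $j\notin E$. Thus $x_j=u_j(p)=0$ on $G$, and $G$ lies in the mirror image of $\Phi(K)$ in the hyperplane $x_j=0$. This mirror image is a different member of $\mathcal F$, since $v_j(K)\ne0$.

\smallskip
\noindent\emph{Case 3: $G$ is given by $p(\lambda)=0$, where $\lambda$ is an endpoint of $K_i$ and $a_{i-1}<\lambda<a_i$.}
Let $I\in B_i$ be the black interval that meets $K_i$ in $\lambda$. Every generator in $G$ has the form $\varepsilon v(J)$ with $J\sim K$ and $p_J(\lambda)=0$, which means $J_i=I$. Let $K'$ arise from $K$ by replacing $K_i$ with the other neighbor of $I$. Then $J\sim K'$ for all these $J$.

If $K'$ is proper, put $K''=K'$. Otherwise $K'_i$ is a point $\{a_j\}$ that also occurs as the entry $K_{i'}$ with $i'=i\pm1$, and we let $K''$ arise from $K'$ by releasing the entry in position $i'$. In both cases $K''$ is proper and $E(K'')\supseteq E$. By \eqref{eq:generators} and \eqref{eq:release}, $G\subseteq\Phi(K'')$. Finally, choose $J\sim K$ with $J_i\neq I$. Then $J_i$ is three steps from $K''_i$, so $v(J)$ lies in $\Phi(K)$ but not in $\Phi(K'')$. Thus $\Phi(K'')\ne\Phi(K)$.

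\smallskip
This proves the claim. Every ridge of a polytope lies in exactly two facets, and any two facets are joined by a sequence of facets in which consecutive members share a ridge. As $\mathcal F$ is nonempty, it contains all facets of $\Pb$. Together with \eqref{eq:inclusion}, this gives
\[
\Pb^*=\conv\{\varepsilon v(K):K\text{ proper and white}\}\subseteq\Pw\subseteq\Pb^*.
\]
So $\Pw=\Pb^*$, and Proposition~\ref{prop:facet} describes the facets of $\Pb$. The arguments used only that the colors alternate, and not that $\{a_0\}$ is white. Exchanging the colors therefore gives the statement for $\Pw$.
\end{proof}

\subsection{The cubical examples}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $a_j=3j$. Consecutive points are four steps apart in the list of cells, so all points are white. The only white interval in $B_i$ is $[3i-2,3i-1]$. Hence $t(K)=0$ for every white state $K$, and $\Pb$ is cubical by Theorem~\ref{thm:polar}. By the same theorem, every facet of $\Pb^*$ is combinatorially a product of triangles and segments.

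Let $K$ be the white state with $K_i=[3i-2,3i-1]$ for all $i$. Every black state $J$ satisfies $J\sim K$, and the polynomials $p_J$ are exactly the polynomials $p$ in the statement of Theorem~\ref{thm:A}. By \eqref{eq:u}, $v_j(J)=c_j|p_J(3j)|$ with constants $c_j>0$ independent of $J$. So $P_d$ is obtained from $\Pb$ by rescaling the coordinates.

All $2$-faces of $P_d$ are quadrilaterals. By \eqref{eq:product}, no facet of $P_d^*$ has a tetrahedral face, and $P_d^*$ itself is not a simplex, being centrally symmetric. Since $d$ is arbitrary, $f^*(2,3)=\infty$. The remaining pairs $(\ell,k)\ne(2,2)$ follow by symmetry and monotonicity.
\end{proof}

\begin{remark}
The first two cases are easy to write down. The vertices of $P_3$ are the $32$ points obtained by sign changes from
\[
(4,2,10),\quad(5,4,5),\quad(8,1,8),\quad(10,2,4).
\]
These four points span a quadrilateral in the plane $x_0+2x_1+x_2=18$. There are $30$ quadrilaterals in all. The eight vertices $(\pm8,\pm1,\pm8)$ have degree three, and the others have degree four. The polytope $P_4$ has $f$-vector $(128,352,336,112)$, and the facets of $P_4^*$ are $64$ cubes and $64$ triangular prisms.
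\end{remark}

\section{Self-dual examples: Proof of Theorem B}\label{sec:B}

In Theorem~\ref{thm:polar}, polarity exchanges the two colors. To obtain a self-dual polytope, we choose the $a_j$ so that reversing the list of cells exchanges the colors as well.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $d$ be even, so that $n$ is odd, and take $a_j=2j$. By Theorem~\ref{thm:polar} and \eqref{eq:product}, the centrally symmetric polytope $\Pb$ has no tetrahedral face. We show that it is linearly isomorphic to $\Pw=\Pb^*$.

The list of cells has $3n+1$ members, which is an even number. The reflection $z\mapsto2n-z$ reverses the list, and hence exchanges the colors. It takes a cell $I\in B_i$ to a cell $\bar I\in B_{n+1-i}$, and it induces a bijection $J\mapsto\bar J$ from black states to white states. For $I\in B_i$ put
\[
\psi_i(I)(z):=\varphi_{n+1-i}(\bar I)(2n-z).
\]
If $I,I'\in B_i$ are neighbors with label $\lambda$, then $\psi_i(I)\psi_i(I')=-(z-\lambda)$. Comparing with \eqref{eq:rule}, we see that the ratios $\psi_i/\varphi_i$ at two neighbors have product $-1$. So $\psi_i(I)/\varphi_i(I)$ is the same rational function $h_i$ for all black $I\in B_i$. Taking $I$ to be a black interval shows that $h_i$ is finite and nonzero at every $a_j$.

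Since $2n-a_j=a_{n-j}$ and $|q'(a_{n-j})|=|q'(a_j)|$, formula \eqref{eq:vector} now gives
\[
v_{n-j}(\bar J)=v_j(J)\prod_{i=1}^n|h_i(a_j)|\qquad\text{for every black state }J.
\]
Thus $\Pw$ is obtained from $\Pb$ by rescaling the coordinates and reversing their order.

For odd $d\ge5$, take a pyramid over the example of dimension $d-1$. A pyramid over a self-dual polytope is self-dual, and taking a pyramid raises $s$ by exactly one.
\end{proof}

\section{Extremal properties: Proof of Theorem C}\label{sec:C}

For $d\ge3$, a $d$-polytope and its dual cannot both be cubical (see \cite{Kal17}). Indeed, giving each facet the metric of a unit cube would turn the boundary sphere into a closed flat manifold. So part (1) of Theorem~\ref{thm:C} is false for $\delta=0$. For part (2) we use the following lemma, which is the counting argument in the proof of \cite[Lemma~2.3]{DFGLZ}.

\begin{lemma}\label{lm:degree}
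A simple $n$-polytope $S$ with no tetrahedral face has at least $\lceil3n/2\rceil$ facets.
\end{lemma}

\begin{proof}
Let $w$ be a vertex of $S$, with neighbors $w_1,\dots,w_n$. Each $w_i$ lies in a facet $G_i$ that does not contain $w$. Suppose that $G_i=G_l$ with $i\ne l$. The $2$-face spanned by the edges $ww_i$ and $ww_l$ meets $G_i$ in a proper face containing $w_i$ and $w_l$. So $w_iw_l$ is an edge.

If three of the $G_i$ were equal, then the $3$-face spanned by the corresponding edges at $w$ would have four pairwise adjacent vertices. Its graph is connected and $3$-regular, so it would be a tetrahedron. Hence there are at least $\lceil n/2\rceil$ distinct facets $G_i$, in addition to the $n$ facets through $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(1) Let $m\ge2$ and $a_j=(2m-1)j$. All points $\{a_j\}$ are white, so no white interval contains any $a_j$. By Theorem~\ref{thm:polar} and \eqref{eq:product}, $P=\Pb$ is cubical and $P^*$ has no tetrahedral face.

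Each block has $m$ black cells, all of them intervals. So there are $m^n$ black states $J$. They are all proper, and each $v(J)$ has positive coordinates. The vectors $v(J)$ are distinct: by Lemma~\ref{lm:pairing}, $v(J)$ determines the set of white states $K$ with $J\sim K$, and this set determines $J$. Hence the facets of $P^*$ correspond bijectively to the pairs $(J,\varepsilon)$. Such a facet is a cube unless $t(J)\ge1$. The fraction of black states with $t(J)\ge1$ is at most $(n-1)/m^2$, which is less than $\delta$ for large $m$.

(2) The vertex figures of a cubical polytope $P$ are simplicial. So the facet of $P^*$ that corresponds to a vertex of $P$ is a simple $n$-polytope, and its number of facets is the degree of that vertex. The bound follows from Lemma~\ref{lm:degree}.

For $P_d$, take the black state with $J_i=[3i-1,3i]$ for odd $i$ and $J_i=[3i-3,3i-2]$ for even $i$. Then $t(J)=\lfloor n/2\rfloor$. The corresponding facet of $P_d^*$ has $3t(J)+2(n-2t(J))=\lceil3n/2\rceil$ facets.
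\end{proof}

\begin{remark}\label{rm:22}
The triangles of $P_d^*$ cannot be removed by using other polygons as factors. Suppose that $P$ is cubical, $d\ge3$, and every facet of $P^*$ is combinatorially a product of segments and of polygons with at least four sides. Then every vertex link of the cubical complex $\partial P$ is a join of $0$-spheres and of cycles of length at least four, and so it is a flag complex. By Gromov's link condition \cite{Gromov}, $\partial P$ would be nonpositively curved, hence aspherical. This is impossible for a sphere of dimension at least two. So one case is left open, and it calls for a different idea.
\end{remark}

\begin{question}
Is $f^*(2,2)$ finite? That is, must every polytope of sufficiently high dimension, or its dual, have a triangular face?
\end{question}

\begin{thebibliography}{99}

\bibitem{Adiprasito}
K.~Adiprasito.
A note on the simplex-cosimplex problem.
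\emph{European J. Combin.} 66 (2017).

\bibitem{AZ}
N.~Amenta and G.~M. Ziegler.
Deformed products and maximal shadows of polytopes.
In \emph{Advances in Discrete and Computational Geometry}, Contemp. Math. 223, Amer. Math. Soc., 1999, 57--90.

\bibitem{BSST1}
A.~I. Bobenko, W.~K. Schief, Yu.~B. Suris and J.~Techter.
On a discretization of confocal quadrics. I. An integrable systems approach.
\emph{J. Integrable Syst.} 1 (2016), xyw005.

\bibitem{BSST2}
A.~I. Bobenko, W.~K. Schief, Yu.~B. Suris and J.~Techter.
On a discretization of confocal quadrics. II. A geometric approach to general parametrizations.
\emph{Int. Math. Res. Not.} 2020, no.~24, 10180--10230.

\bibitem{DFGLZ}
J.~A. De Loera, E.~X. Fang, S.~Guo, J.~Lu and H.~Zheng.
On unavoidable faces of high-dimensional polytopes.
arXiv:2609.00397, 2026.

\bibitem{Gromov}
M.~Gromov.
Hyperbolic groups.
In \emph{Essays in Group Theory}, Math. Sci. Res. Inst. Publ. 8, Springer, 1987, 75--263.

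\bibitem{Grunbaum}
B.~Gr\"unbaum.
\emph{Convex Polytopes}, second edition.
Graduate Texts in Mathematics 221, Springer, 2003.

\bibitem{Kalai}
G.~Kalai.
On low-dimensional faces that high-dimensional polytopes must have.
\emph{Combinatorica} 10 (1990), 271--280.

\bibitem{Kal17}
G.~Kalai.
Polytope skeletons and paths.
In \emph{Handbook of Discrete and Computational Geometry}, third edition, Chapter~19, CRC Press, 2017.

\bibitem{MKK}
G.~Meisinger, P.~Kleinschmidt and G.~Kalai.
Three theorems, with computer-aided proofs, on three-dimensional faces and quotients of polytopes.
\emph{Discrete Comput. Geom.} 24 (2000), 413--420.

\bibitem{Shannon}
R.~W. Shannon.
Simplicial cells in arrangements of hyperplanes.
\emph{Geom. Dedicata} 8 (1979), 179--187.

\end{thebibliography}

\end{document}
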